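\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times,fullpage}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\VC}{\mbox{\sc vc}}
\newcommand{\LP}{\mbox{\sc lp}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Optimal NP-Hardness of Vertex Cover on $k$-Partite Hypergraphs\\
With and Without the Partition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lov\'asz's algorithm finds a vertex cover within a factor $\frac k2$ of the
optimum in a $k$-uniform $k$-partite hypergraph, provided that it is handed the
partition. Sachdeva and Saket showed that this factor is nearly optimal unless
P${}={}$NP, and the recent proof of the Unique Games Conjecture implies that it
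is optimal.

We determine what happens when the partition is withheld. For every $k\ge3$ the
threshold for finding a cover becomes exactly $k-1$, although the size of the
optimum can still be estimated within $\frac k2$. The lower bound rests on a
form of hypergraph vertex cover hardness with perfect completeness. It is
NP-hard to distinguish $k$-uniform hypergraphs that are strongly
$(k+1)$-colorable, are $(k-1)$-rainbow colorable, and have a cover of density
$\frac1k+\eps$, from those in which every cover has density at least $1-\eps$.
All three parameters are best possible.

The reduction starts from ordinary Label Cover and does not use Unique Games. Its
analysis combines a junta theorem for Lipschitz functions with a counting lemma
on \emph{padded} subsets of a grid. The same reduction turns the LP integrality
gap of any hypergraph into NP-hardness, and so gives a short direct proof of the
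threshold $\frac k2$ as well.
\end{abstract}

\section{Introduction}

Let $G$ be a $k$-uniform hypergraph. A set of vertices is a \emph{vertex cover}
if it meets every hyperedge, and is \emph{independent} if it contains no
hyperedge. We write $\VC(G)$ for the least size of a cover. We write $\LP(G)$ for
the minimum of $\sum_v x_v$ over all $x\ge0$ that give each hyperedge total
weight at least $1$.

Rounding this LP approximates $\VC(G)$ within a factor $k$. Dinur, Guruswami,
Khot and Regev~\cite{DGKR} proved NP-hardness of the factor $k-1-\eps$. Khot and
Regev~\cite{KR} obtained $k-\eps$ from the Unique Games Conjecture (UGC), and
Kumar, Manokaran, Tulsiani and Vishnoi~\cite{KMTV} showed that under the UGC
integrality gaps of covering LPs yield hardness in general. In 2026 a preprint of
OpenAI proved the UGC~\cite{OAI-UG}, and a companion preprint treats vertex cover
in graphs~\cite{OAI-VC}.

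\medskip
\noindent{\it\large Vertex Cover on $k$-partite Hypergraphs}
\smallskip

A $k$-uniform hypergraph is \emph{$k$-partite} if its vertices can be split into
$k$ parts so that every hyperedge has one vertex in each. On this class the LP is
twice as accurate.

\begin{Thm}[Lov\'asz~\cite{Lovasz}]\label{thm:lovasz}
If $G$ is $k$-uniform and $k$-partite, then $\VC(G)\le\frac k2\LP(G)$. Given the
partition, a cover of at most this size can be found in polynomial time.
\end{Thm}

\begin{Thm}[Aharoni, Holzman and Krivelevich~\cite{AHK}]\label{thm:ahk}
For all $k\ge3$ and $\eps>0$, some $k$-uniform $k$-partite hypergraph $H$ has
$\VC(H)\ge(\frac k2-\eps)\LP(H)$.
\end{Thm}

With the partition given, Guruswami and Saket~\cite{GS} proved NP-hardness of
$\frac k4-\eps$ and UGC-hardness of $\frac k2-\eps$. Sachdeva and
Saket~\cite{SS} raised the NP-hardness factor to
$\frac k2-1+\frac1{2k}-\eps$. By~\cite{GS} and~\cite{OAI-UG}, the threshold is
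now known to be $\frac k2$.

All of this work assumes that the partition is part of the input. The assumption
is substantial, since for $k\ge3$ the partition is NP-hard to compute. Yet the
inequality in Theorem~\ref{thm:lovasz} does not depend on knowing it, so the LP
still reveals that a small cover exists. Can such a cover be found?

A negative answer needs perfect completeness. The YES instances of the reduction
must be exactly $k$-partite. Its NO instances must have $\VC>\frac k2\LP$, and so
must lie outside the class. Reductions from Unique Games typically give only
structure that holds after deleting a small fraction of the vertices, as in the
work of Bansal and Khot~\cite{BK}.

Two exact relaxations of $k$-partiteness have been studied. A \emph{strong
$q$-coloring} gives distinct colors to the vertices of each hyperedge. A
\emph{rainbow $q$-coloring} puts all $q$ colors on each hyperedge. For $q=k$ both
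are $k$-partitions. Guruswami and Lee~\cite{GL} proved hardness of coloring
$\lfloor k/2\rfloor$-rainbow colorable hypergraphs. Brakensiek and
Guruswami~\cite{BG} showed, assuming their V Label Cover conjecture, that linear
size independent sets are hard to find in $(k-1)$-rainbow colorable hypergraphs
and in strongly $\lceil k+\sqrt k-\frac12\rceil$-colorable ones. Fei, Minzer and
Wang~\cite{FMW} obtained this conclusion unconditionally for $8$-colorable graphs
and $2$-colorable $3$-uniform hypergraphs, and~\cite{OAI-3col} did so for
$3$-colorable graphs.

\medskip
\noindent{\bf Our Contribution.} We find the exact threshold without the
partition. Below, calling a task NP-hard on a class of inputs means that a
polynomial time algorithm that succeeds on the whole class would give P${}={}$NP.

\begin{Thm}\label{thm:main}
Let $k\ge3$ and $\eps>0$. Given a $k$-uniform $k$-partite hypergraph $G$ without
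its partition, it is NP-hard to find a vertex cover of size at most
$(k-1-\eps)\VC(G)$. A cover of size at most $(k-1)\VC(G)$ can be found in
polynomial time.
\end{Thm}

On this class, therefore, estimation has threshold $\frac k2$ and search has
threshold $k-1$. Moreover, a $k$-partite hypergraph maps homomorphically to every
$k$-uniform hypergraph $T$ that has a hyperedge. So no promise of a hidden
$T$-coloring, for any $T$, can save more than $1$ from the trivial factor $k$.
The lower bound is a consequence of the following theorem.

\begin{Thm}\label{thm:structure}
For all $k\ge2$ and $\eps>0$, given a $k$-uniform hypergraph on $n$ vertices, it
is NP-hard to distinguish between these cases:
\begin{itemize}
\item {\bf YES Case:} It is strongly $(k+1)$-colorable, it is $(k-1)$-rainbow
colorable, and it has a vertex cover of size at most $(\frac1k+\eps)n$.
\item {\bf NO Case:} Every independent set has size at most $\eps n$.
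\end{itemize}
\end{Thm}

None of the three parameters can be improved. A cover of density below $\frac1k$
is detected by the LP. A $k$-partite hypergraph can be $2$-colored efficiently
(Appendix~\ref{sec:rounding}), which excludes $k$ colors in either sense.
Theorem~\ref{thm:structure} also shows that the threshold on strongly
$(k+1)$-colorable hypergraphs is the full factor $k$ when the coloring is hidden.
Its coloring statement for $k=2$ is that of~\cite{OAI-3col}.

The same reduction reproves the threshold with the partition given. The next
statement also follows from the UGC by the methods of~\cite{KMTV,GS}, so only its
proof is new. With Theorem~\ref{thm:ahk} it gives the factor $\frac k2-\eps$.

\begin{Thm}\label{thm:gap}
Fix $\eps>0$ and a $k$-uniform hypergraph $H$ with at least one hyperedge. Given
a $k$-uniform hypergraph $G$ together with a homomorphism $G\to H$, it is NP-hard
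to approximate $\VC(G)$ within $\VC(H)/\LP(H)-\eps$.
\end{Thm}

\noindent{\bf Techniques.} All our hardness results come from one graph, on which
a large cyclic group acts by rotations (Theorem~\ref{thm:graph}). In the YES case
the vertices can be placed on a circle, compatibly with the rotations, so that
all edges are short. Arcs of this circle supply both the colorings and the small
covers. In the NO case every set of vertices dominates almost every orbit that it
meets. This is what forces hyperedges into any large set.

A vertex of the graph is a sum of many Long Code tables, one for each of $d$
\emph{positions}. Every pair of positions shares its own Label Cover constraint.
Each table is truncated at some height, and a position of height zero does not
reveal its question. To a set of vertices we associate the distance to that set.
This function is Lipschitz, so it has a large Fourier coefficient in any two
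positions of full height, and the two frequencies respect the constraint between
the positions.

The difficulty is that the frequency at one position may depend on the question
at the other. We overcome it by considering the set of height vectors at which a
given frequency is large. Parseval's identity shows that these sets are
\emph{padded}: stepping out of them enlarges them only boundedly. We prove that a
padded set reaches height zero in all but a bounded number of directions. Hence
the frequency can already be seen at a point where the other question is hidden.

Several ingredients come from earlier work. Pairwise constraints between
positions, and the use of the distance to an independent set, appear
in~\cite{OAI-VC}. Circle-valued tables of varying amplitude, analyzed through
Austin's junta theorem~\cite{Austin}, appear in~\cite{OAI-3col}. (The methods of
these two preprints, and the statement of the second, are quoted from memory. We
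use no result from either.) The rounding in Theorem~\ref{thm:main} is the one for
$2$-colored hypergraphs from~\cite{AHK}, and it is known that $k$-partite
hypergraphs can be $2$-colored efficiently~\cite{McDiarmid}. What we add is the
padding argument, the resulting Theorem~\ref{thm:graph}, and its consequences for
hypergraphs. The constants in the reduction are very large and we have not
optimized them.

Section~\ref{sec:padded} proves the facts we need about padded sets and Lipschitz
functions. Section~\ref{sec:lc} recalls Label Cover. Section~\ref{sec:redn}
contains the reduction and the hardness proofs, and Appendix~\ref{sec:rounding}
contains the algorithm.

\section{Padded Sets and Lipschitz Functions}\label{sec:padded}

Let $J$ be a finite nonempty set, let $m\ge1$, and put $Q=\{0,\dots,m\}^J$. If
$t\in Q$ and $t_j\ge1$, we call $t-\mathbf e_j$ a \emph{lower neighbor} of $t$.

\begin{Def}
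A pair $P\subseteq C\subseteq Q$ is \emph{padded} if $C$ contains all lower
neighbors of all points of $P$. The set $P$ \emph{avoids} the direction $j\in J$
if $t_j\ge1$ for every $t\in P$.
\end{Def}

The bound in the next lemma does not depend on the dimension $|J|$.

\begin{Lem}\label{lem:pad}
Let $P\subseteq C$ be padded, with $P\ne\emptyset$ and $|C|\le K|P|$ for an
integer $K$. Then $P$ avoids fewer than $B(K,m):=(2^mK)^m$ directions.
\end{Lem}
\begin{proof}
Let $P_0=P$ and let $J_0$ be the set of avoided directions. For $i=1,\dots,m$ we
find $P_i\subseteq P_{i-1}$ and $J_i\subseteq J_{i-1}$ with
\[
|P_i|\ge2^{-i}|P|,\qquad
|J_i|=\Bigl\lfloor\frac{|J_{i-1}|}{2^iK}\Bigr\rfloor,\qquad
t_j\ge i+1\ \text{ for all }t\in P_i,\ j\in J_i .
\]
The first and third conditions hold for $i=0$.

Suppose that stage $i-1$ is complete. Consider the pairs $(t,j)$ with
$t\in P_{i-1}$, $j\in J_{i-1}$ and $t_j=i$. The point $t-\mathbf e_j$ lies in
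$C$, and $j$ is its only coordinate in $J_{i-1}$ with value below $i$. So this
point determines the pair, and
\[
\sum_{j\in J_{i-1}}\bigl|\{t\in P_{i-1}:t_j=i\}\bigr|
\ \le\ |C|\ \le\ 2^{i-1}K\,|P_{i-1}| .
\]
Let $J_i$ index the $\lfloor|J_{i-1}|/(2^iK)\rfloor$ smallest terms of this sum.
These terms add up to at most $|P_{i-1}|/2$. Removing the points that they count
leaves the required set $P_i$.

The set $P_m$ is nonempty and no coordinate can be $m+1$, so $J_m=\emptyset$.
Therefore $|J_0|<\prod_{i=1}^m2^iK\le B(K,m)$.
\end{proof}

We apply the lemma to many sets at once.

\begin{Lem}\label{lem:family}
Let $(P_n\subseteq C_n)_n$ be a finite family of padded pairs, such that every
point of $Q$ lies in at most $M$ of the sets $C_n$. For every integer $K\ge1$ and
a uniformly random $(t,j)\in Q\times J$,
\[
\Pr\bigl[\text{some $P_n$ contains $t$ and avoids $j$}\bigr]
\ \le\ M\Bigl(\frac1K+\frac{B(K,m)}{|J|}\Bigr).
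\]
\end{Lem}
\begin{proof}
We have $\sum_n|C_n|\le M|Q|$. So the sets $P_n$ with $|C_n|>K|P_n|$ together
contain at most $M|Q|/K$ points. Any other point lies in at most $M$ sets $P_n$,
and by Lemma~\ref{lem:pad} each of them avoids fewer than $B(K,m)$ directions.
\end{proof}

We turn to Lipschitz functions. Let $\T=\mathbb R/\Z$, and let $\|\cdot\|$ denote
the distance to $0$ in $\T$. We regard $\Z_N$ as the subgroup $\frac1N\Z/\Z$ when
measuring distances, so that $\|s\|\le|s|/N$ for an integer $s$. On $\T^I$ and
$\Z_N^I$ we use the norm $\|y\|=\max_a\|y(a)\|$. For $g:\Z_N^I\to\mathbb R$ and
$n\in\Z_N^I$, put $\hat g(n)=\E_y\,g(y)e^{-2\pi i\langle n,y\rangle/N}$.

The following is a discrete form of Austin's junta theorem~\cite{Austin}. We
derive it from hypercontractivity on the circle~\cite{Weissler}, in this form.
Let $\mathsf H_s$ be the operator on $L^2(\T^I)$ that multiplies the character of
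frequency $n\in\Z^I$ by $e^{-s|n|^2}$, where $|n|^2=\sum_an(a)^2$. For each $s>0$
there is a $p\in(1,2)$, independent of $I$, such that
$\|\mathsf H_s\varphi\|_2\le\|\varphi\|_p$ for all $\varphi$.

\begin{Lem}\label{lem:heavy}
For all $\alpha\in(0,1]$ and $L\ge1$ there are $\tau\in(0,1]$, $D$ and $N_1$ with
the following property. Let $N\ge N_1$, let $I$ be any finite set, and let
$g:\Z_N^I\to[-1,1]$ be $L$-Lipschitz with $\E g^2\ge\alpha$. Then
$|\hat g(n)|\ge\tau$ for some $n$ with $|\supp n|\le D$.
\end{Lem}
\begin{proof}
Extend $g$ to an $L$-Lipschitz function $h:\T^I\to[-1,1]$, for instance by
truncating $\min_z\,(g(z)+L\|y-z\|)$. A uniform point of $\T^I$ is a uniform grid
point plus an offset in $[0,1/N)^I$. So $\E h^2\ge\alpha-2L/N\ge\alpha/2$ once
$N_1$ is large. The function $h$ is differentiable almost everywhere. As it is
Lipschitz in the maximum norm, $\sum_a|\partial_ah|\le L$ almost everywhere.

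In particular $\sum_n|n|^2|\hat h(n)|^2\le L^2$. With
$D=\lceil8L^2/\alpha\rceil$, the frequencies with $|n|^2>D$ thus carry Fourier
weight at most $\alpha/8$. Take $s=1/D$ and the corresponding $p$. For every
$a\in I$,
\[
\sum_{|n|^2\le D,\ n(a)\ne0}|\hat h(n)|^2
\ \le\ e^2\|\mathsf H_s\partial_ah\|_2^2
\ \le\ e^2\|\partial_ah\|_p^2
\ \le\ e^2L^{2-2/p}\|\partial_ah\|_1^{2/p}.
\]
Let $I_0=\{a:\|\partial_ah\|_1\ge\beta\}$, so that $|I_0|\le L/\beta$. Summed over
$a\notin I_0$, the right side is at most $e^2L^{3-2/p}\beta^{2/p-1}$. This is at
most $\alpha/8$ for a suitable $\beta=\beta(\alpha,L)>0$.

Weight at least $\alpha/4$ remains on frequencies that are supported in $I_0$ and
have $|n|^2\le D$. There are at most $(2D+1)^{L/\beta}$ of these. One of them
therefore has $|\hat h(n)|\ge2\tau$, where
$2\tau:=\sqrt{\alpha/4}\,(2D+1)^{-L/(2\beta)}$. Since $\sum_a|n(a)|\le D$, its
support has size at most $D$, and
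$|\hat h(n)-\hat g(n\bmod N)|\le(L+2\pi D)/N$. The last quantity is at most
$\tau$ once $N_1$ is large.
\end{proof}

\section{Label Cover}\label{sec:lc}

An instance $\Phi$ of Label Cover consists of a bipartite multigraph $(U,W,E)$,
an alphabet $\Sigma$, and a map $\pi_e:\Sigma\to\Sigma$ for each edge $e$. A
labeling $\lambda:U\cup W\to\Sigma$ satisfies the edge $e=(u,w)$ if
$\pi_e(\lambda(u))=\lambda(w)$. The PCP Theorem~\cite{AS,ALMSS} and the Parallel
Repetition Theorem~\cite{Raz} give the only hardness result on which our proofs
rely.

\begin{Thm}\label{thm:lc}
For every $\eta>0$ there is a finite alphabet $\Sigma$ for which it is NP-hard to
distinguish between these cases:
\begin{itemize}
\item {\bf YES Case:} Some labeling satisfies all edges of $\Phi$.
\item {\bf NO Case:} No labeling satisfies more than an $\eta$ fraction of the
edges.
\end{itemize}
\end{Thm}

\section{Hardness Reduction}\label{sec:redn}

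We consider graphs $\Gamma$ whose vertex set $V$ carries a free action
$v\mapsto v+s$ of $\Z_N$ by automorphisms. For $A\subseteq V$, let $\Gamma[A]$
consist of $A$ and all its neighbors, and write $\Gamma[v]=\Gamma[\{v\}]$. An
orbit is \emph{split} by $A$ if it meets $A$ but is not contained in $\Gamma[A]$.

\begin{Thm}\label{thm:graph}
For every $\delta\in(0,1)$ and every sufficiently large $N$, given a graph
$\Gamma$ with such an action, it is NP-hard to distinguish between these cases:
\begin{itemize}
\item {\bf YES Case:} There is a map $\theta:V\to\Z_N$ with
$\theta(v+s)=\theta(v)+s$ for all $v,s$, and $\|\theta(u)-\theta(v)\|\le\delta$
for every edge $uv$.
\item {\bf NO Case:} Every $A\subseteq V$ splits at most a $\delta$ fraction of
the orbits.
\end{itemize}
\end{Thm}

We prove this in Sections~\ref{sec:constr}--\ref{sec:sound}, and pass to
hypergraphs in Section~\ref{sec:hyper}.

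\subsection{Construction of the Graph}\label{sec:constr}

{\bf Parameters.} These are chosen in the following order. None depends on
$\Sigma$.
\begin{enumerate}
\item Put $L=2/\delta$ and $\alpha=\delta^2/64$. Let $\tau,D,N_1$ be given by
Lemma~\ref{lem:heavy} for $\alpha/4$ and $2L$.
\item Let $N\ge\max(N_1,4L/\tau)$ be arbitrary, and put $m=N-1$.
\item Put $\gamma=\alpha\tau^4/(2048N)$ and $K=\lceil1/\gamma\rceil$.
\item Take $d\ge1+B(K,m)/\gamma$ so large that a binomial variable $S$ with
parameters $(d,1/N)$ satisfies
\begin{equation}\label{eq:lln}
\E\Bigl|\frac{N^2S(S-1)}{d(d-1)}-1\Bigr|\le\frac\alpha2 .
\end{equation}
This is possible by the law of large numbers.
\item Put $\ell=4DN^d/\tau^2$, and take $\eta<\alpha\tau^2/(32\ell^2)$.
\end{enumerate}
Let $\Phi$ be an instance from Theorem~\ref{thm:lc} with this $\eta$.

\smallskip
\noindent{\bf Seeds.} The elements of $[d]=\{1,\dots,d\}$ are called
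\emph{positions}. A \emph{seed} $\sigma$ assigns an edge $e_{ij}\in E$ to each
pair of positions $i<j$. Position $i$ receives the endpoint of $e_{ij}$ in $U$,
and position $j$ receives its endpoint in $W$. The \emph{question} $q_i(\sigma)$
is the tuple of the $d-1$ endpoints that position $i$ receives. Its set of
answers is $M_i=\Sigma^{[d]\setminus\{i\}}$. The consistent tuples of answers
form the nonempty set
\[
X_\sigma=\Bigl\{x\in\textstyle\prod_iM_i\ :\
\pi_{e_{ij}}(x_i(j))=x_j(i)\ \text{ for all }i<j\Bigr\}.
\]

\noindent{\bf Vertices.} The set $V$ consists of all tuples $v=(\sigma,t,y,c)$,
where $\sigma$ is a seed, $t\in\{0,\dots,m\}^d$ is a vector of \emph{heights},
$y=(y_1,\dots,y_d)$ is a list of \emph{tables} $y_i\in\Z_N^{M_i}$, and
$c\in\Z_N$. The group $\Z_N$ acts by adding to $c$. Representing table entries in
$\{0,\dots,m\}$, we associate with $v$ the function $\Theta_v:X_\sigma\to\Z_N$
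given by
\[
\Theta_v(x)=c+\sum_{i=1}^d\min\bigl(y_i(x_i),\,t_i\bigr)\pmod N .
\]
A position of height $m$ contributes $y_i(x_i)$, and a position of height $0$
contributes nothing.

\smallskip
\noindent{\bf Edges.} We first place two kinds of links on $V$.
\begin{enumerate}
\item[(a)] Any two vertices $v,v'$ with the same seed $\sigma$ are joined by a
link of length $\max_{x\in X_\sigma}\|\Theta_v(x)-\Theta_{v'}(x)\|$.
\item[(b)] The vertices $(\sigma,t,y,c)$ and $(\sigma',t,y,c)$ are joined by a
link of length $0$ if $q_i(\sigma)=q_i(\sigma')$ for every $i$ with $t_i>0$.
\end{enumerate}
Let $\dist$ be the shortest path distance along links. Two distinct vertices are
adjacent in $\Gamma$ if their distance is at most $\delta$. The action of $\Z_N$
is free and preserves $\dist$. The number of vertices is $|E|^{\binom d2}$ times
a constant, so the construction takes polynomial time.

\subsection{Completeness}

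Let $\lambda$ satisfy all edges of $\Phi$. For a seed $\sigma$, let $x_i(\sigma)$
list the labels that $\lambda$ gives to the endpoints in $q_i(\sigma)$. Then
$x(\sigma)\in X_\sigma$. For a vertex $v$ with seed $\sigma$, put
$\theta(v)=\Theta_v(x(\sigma))$. Clearly $\theta(v+s)=\theta(v)+s$.

Along a link of type (a), $\theta$ moves by at most the length of the link. Along
a link of type (b) it does not move, because $x_i(\sigma)$ depends only on
$q_i(\sigma)$. Hence $\|\theta(u)-\theta(v)\|\le\dist(u,v)$ for all $u,v$.

\subsection{Soundness}\label{sec:sound}

Suppose that some $A\subseteq V$ splits more than a $\delta$ fraction of the
orbits. We shall find a labeling that satisfies more than an $\eta$ fraction of
the edges of $\Phi$. Define
\[
F(v)=\min\bigl(1,\dist(v,A)/\delta\bigr),\qquad
f(v)=F(v)-\E_{s\in\Z_N}F(v+s).
\]
Then $|f|\le1$, the function $f$ has mean zero on every orbit, and $f$ is
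$L$-Lipschitz with respect to $\dist$.

A split orbit contains a point where $F=0$ and a point where $F=1$. Since
$\dist(v,v+s)\le\|s\|$, we have $F\le\frac14$ on at least a $\delta/4$ fraction
of that orbit, and $F\ge\frac34$ on at least a $\delta/4$ fraction. So the mean
of $f^2$ over the orbit is at least $\delta/64$. It follows that
$\E_{v\in V}f(v)^2\ge\alpha$.

Let $\mathcal D$ be the following distribution on triples $(i,j,v)$. Choose a
uniform ordered pair $(i,j)$ of distinct positions, and then a uniform vertex $v$
subject to $t_i=t_j=m$. If $S$ counts the positions of height $m$, the law of $v$
has density $N^2S(S-1)/(d(d-1))$ with respect to the uniform law. By
\eqref{eq:lln},
\begin{equation}\label{eq:mass}
\E_{\mathcal D}\,f(v)^2\ge\alpha/2 .
\end{equation}

For a position $i$, a frequency $n\in\Z_N^{M_i}$ and a vertex $v$ with $t_i=m$,
let $\hat f_i(n;v)$ be the Fourier coefficient at $n$ of $f$, viewed as a
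function of $y_i$ with the other components of $v$ held fixed. It does not depend
on $y_i$. We say that $n$ is \emph{heavy at $(i,v)$} if
$|\hat f_i(n;v)|\ge\tau/2$.

For $i<j$, call $n_i\in\Z_N^{M_i}$ and $n_j\in\Z_N^{M_j}$ \emph{compatible} if
both supports have size at most $D$, and $\pi_{e_{ij}}(a(j))=b(i)$ for some
$a\in\supp n_i$ and $b\in\supp n_j$. For $i>j$, exchange the two roles.

\begin{Lem}\label{lem:compatible}
With probability at least $\alpha\tau^2/16$ over $(i,j,v)\sim\mathcal D$, there
are compatible $n_i,n_j$ that are heavy at $(i,v)$ and $(j,v)$ respectively.
\end{Lem}
\begin{proof}
Fix everything except the tables $y_i,y_j$, and write $g(y_i,y_j)=f(v)$. By
\eqref{eq:mass}, we have $\E g^2\ge\alpha/4$ with probability at least
$\alpha/4$. Assume that this holds and, by symmetry, that $i<j$. As $t_i=t_j=m$,
the links of type (a) make $g$ a $2L$-Lipschitz function. Lemma~\ref{lem:heavy}
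gives $n_i,n_j$, with supports of size at most $D$, such that
$|\hat g(n_i,n_j)|\ge\tau$.

Let $z:\Sigma\to\Z_N$ be arbitrary. Add $z(\pi_{e_{ij}}(a(j)))$ to each entry
$y_i(a)$, and subtract $z(b(i))$ from each entry $y_j(b)$. This does not change
$\Theta_v$ on $X_\sigma$, and hence does not change $g$. Since
$\hat g(n_i,n_j)\ne0$, we get
\begin{equation}\label{eq:project}
\sum_{a:\,\pi_{e_{ij}}(a(j))=\beta}n_i(a)\ =\sum_{b:\,b(i)=\beta}n_j(b)
\qquad\text{in $\Z_N$, for every }\beta\in\Sigma .
\end{equation}
Adding $s$ to all entries of $y_i$ has the same effect on $\Theta_v$ as adding
$s$ to $c$. So $g$ averages to zero under these shifts, and therefore
$\sum_an_i(a)\ne0$. Thus both sides of \eqref{eq:project} are nonzero for some
$\beta$, which shows that $n_i$ and $n_j$ are compatible.

Finally, $\E_{y_j}|\hat f_i(n_i;v)|\ge|\hat g(n_i,n_j)|\ge\tau$ and
$|\hat f_i|\le1$. So $n_i$ is heavy at $(i,v)$ with probability at least $\tau/2$
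over $y_j$. Likewise $n_j$ is heavy at $(j,v)$ with probability at least $\tau/2$
over $y_i$. The first event depends only on $y_j$ and the second only on $y_i$,
so they are independent.
\end{proof}

\subsubsection{Lists of frequencies}

For $v=(\sigma,t,y,c)$ and distinct positions $i,j$, define
\[
\Lambda_{ij}(v)=\bigl\{n:\ n\text{ is heavy at }(i,(\sigma,t',y,c))
\text{ for some $t'$ with }t'_i=m,\ t'_j=0\bigr\}.
\]
By Parseval's identity, $|\Lambda_{ij}(v)|\le4N^d/\tau^2$.

When $t'_j=0$, changing $y_j$ keeps the vertex at distance $0$, by a link of type
(a). Changing $\sigma$ while preserving every question other than $q_j$ does the
same, by a link of type (b). Consequently
\begin{equation}\label{eq:local}
\Lambda_{ij}(v)\text{ depends only on $c$, the tables }(y_l)_{l\ne i,j}
\text{ and the questions }(q_l(\sigma))_{l\ne j}.
\end{equation}
The next lemma shows that these lists nevertheless capture the heavy frequencies.

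\begin{Lem}\label{lem:capture}
For $(i,j,v)\sim\mathcal D$, the probability that some frequency is heavy at
$(i,v)$ but is not in $\Lambda_{ij}(v)$ is at most $\alpha\tau^2/64$.
\end{Lem}
\begin{proof}
Fix $i,\sigma,y,c$. Let $J=[d]\setminus\{i\}$, and identify the height vectors
that have $t_i=m$ with $Q=\{0,\dots,m\}^J$. Writing $v_t=(\sigma,t,y,c)$, put
\[
P_n=\{t\in Q:|\hat f_i(n;v_t)|\ge\tau/2\},\qquad
C_n=\{t\in Q:|\hat f_i(n;v_t)|\ge\tau/4\}.
\]
Lowering one height by $1$ changes each value of $\Theta_v$ by at most $1$,
whatever the tables are. It therefore changes $f$, and each coefficient
$\hat f_i(n;\cdot)$, by at most $L/N\le\tau/4$. So every pair $P_n\subseteq C_n$
is padded. By Parseval's identity, each $t$ lies in at most $16/\tau^2$ of the
sets $C_n$.

The event in the lemma says exactly that some $P_n$ contains $t$ and avoids $j$.
For a uniform pair $(t,j)$, Lemma~\ref{lem:family} bounds its probability by
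$(16/\tau^2)\cdot2\gamma$. Under $\mathcal D$ the pair is uniform conditioned on
$t_j=m$, which is an event of probability $1/N$. The probability under
$\mathcal D$ is thus at most $32N\gamma/\tau^2=\alpha\tau^2/64$.
\end{proof}

\subsubsection{Counting the satisfied constraints}

The distribution $\mathcal D$ is symmetric in $i$ and $j$, so
Lemma~\ref{lem:capture} applies in both orders. Together with
Lemma~\ref{lem:compatible}, it shows that with probability at least
$\alpha\tau^2/32$ the lists $\Lambda_{ij}(v)$ and $\Lambda_{ji}(v)$ contain a
compatible pair.

Name the two positions so that $i<j$. Fix all random choices other than the edge
$e=e_{ij}$, in such a way that this probability over $e\in E$ is still at least
$\alpha\tau^2/32$. Write $e=(u,w)$, and define
\begin{align*}
S(u)&=\{a(j):\ a\in\supp n,\ n\in\Lambda_{ij}(v),\ |\supp n|\le D\},\\
S(w)&=\{b(i):\ b\in\supp n,\ n\in\Lambda_{ji}(v),\ |\supp n|\le D\}.
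\end{align*}
The edge $e$ enters the questions only by supplying $u$ to $q_i$ and $w$ to
$q_j$. By \eqref{eq:local}, the first set is therefore a function of $u$ alone,
and the second is a function of $w$ alone. Each has at most $\ell$ elements. For
at least an $\alpha\tau^2/32$ fraction of the edges,
$\pi_e(S(u))\cap S(w)\ne\emptyset$.

Label each vertex of $\Phi$ by a random element of its set, or arbitrarily if the
set is empty. In expectation this satisfies at least an
$\alpha\tau^2/(32\ell^2)>\eta$ fraction of the edges. So $\Phi$ is not a NO
instance, and Theorem~\ref{thm:graph} is proved. \qed

\subsection{From the Graph to Hypergraphs}\label{sec:hyper}

In the YES case of Theorem~\ref{thm:graph}, put $\phi(v)=\theta(v)/N\in\T$. The
map $\theta$ is a bijection on every orbit. Hence, for a closed arc of length
$a$, at most an $a+1/N$ fraction of the vertices have $\phi(v)$ in that arc. We
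always take $N\ge1/\delta$.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Take $\delta<\min\bigl(\frac\eps3,\frac1{2k(k+1)}\bigr)$, and let $N$ be a large
multiple of $k$. We build a hypergraph $G$ on the vertex set $V$ of $\Gamma$. Its
hyperedges are all sets $\{u_0,\dots,u_{k-1}\}$ such that, for some $v\in V$,
\[
u_i\in\Gamma[v+iN/k]\qquad(i=0,\dots,k-1).
\]
If for some $v$ these $k$ neighborhoods are not pairwise disjoint, then $\Gamma$
is not a YES instance, as the next paragraph shows. In that case we output
instead the complete $k$-uniform hypergraph on $k\lceil1/\eps\rceil$ vertices,
which satisfies the NO condition. So the output is always $k$-uniform.

In the YES case, $\phi(u_i)$ is within $\delta$ of $\phi(v)+i/k$. Any two of
these points are at distance at least $\frac1k-2\delta>\frac1{k+1}$. Cutting $\T$
into $k+1$ equal half-open arcs therefore gives a strong coloring. Also, every
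closed arc of length $\frac1k+2\delta$ contains one of the points $\phi(u_i)$.
The preimage of such an arc is a vertex cover of density at most
$\frac1k+3\delta$. Since $\frac1k+2\delta<\frac1{k-1}$, cutting $\T$ into $k-1$
equal half-open arcs gives a rainbow coloring.

In the NO case, let $A$ be independent in $G$. If the orbit of some $v$ were
contained in $\Gamma[A]$, we could choose every $u_i$ in $A$ and obtain a
hyperedge. So $A$ splits every orbit that it meets, and $|A|\le\delta|V|$.
\end{proof}

\begin{proof}[Proof of the hardness in Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:structure} with uniformity $k-1\ge2$ and a small error
$\eps'$. Call the resulting hypergraph $G_0$, and let $n$ be its number of
vertices. Form $G$ by adding a new private vertex to each hyperedge of $G_0$. In
a cover of $G$, a private vertex can be replaced by any other vertex of its
hyperedge. Hence $\VC(G)=\VC(G_0)$.

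In the YES case $G_0$ has a strong $k$-coloring, and each hyperedge misses
exactly one color. Giving that color to its private vertex shows that $G$ is
$k$-partite. Moreover, $\VC(G)\le(\frac1{k-1}+\eps')n$. In the NO case
$\VC(G)\ge(1-\eps')n$.

Choose $\eps'$ so that $(k-1-\eps)(\frac1{k-1}+\eps')<1-\eps'$. Run the supposed
algorithm on $G$ up to its polynomial time bound, and accept if it returns a
cover of size less than $(1-\eps')n$. This accepts every YES instance and no NO
instance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $Y$ be the vertex set of $H$, and let $x\in[0,1]^Y$ be a rational optimal LP
solution. Take $\delta$ small, and take $N$ large with every $Nx_w$ an integer.
The vertex set of $G$ is $Y\times V$. Order each hyperedge of $H$ as
$(w_1,\dots,w_k)$, and put $s_i=N\sum_{l<i}x_{w_l}$. For all $v\in V$ and all
$u_i\in\Gamma[v-s_i]$, add the hyperedge $\{(w_1,u_1),\dots,(w_k,u_k)\}$. The
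projection onto $Y$ is a homomorphism to $H$.

In the YES case, the arcs $s_i/N+[0,x_{w_i}]$ cover $\T$. If the $i$th arc
contains $\phi(v)$, then $\phi(u_i)$ lies in the arc $[-\delta,x_{w_i}+\delta]$.
So $\{(w,u):\phi(u)\in[-\delta,x_w+\delta]\}$ is a cover, and
$\VC(G)\le(\LP(H)+3\delta|Y|)\,|V|$.

In the NO case, let $C$ be a cover of $G$ and put $A_w=\{u:(w,u)\notin C\}$. At
least a $1-\delta|Y|$ fraction of the orbits $O$ are split by none of the sets
$A_w$. For such an orbit, $\{w:A_w\cap O=\emptyset\}$ is a cover of $H$. Indeed,
otherwise some hyperedge $(w_1,\dots,w_k)$ has $O\subseteq\Gamma[A_{w_i}]$ for
every $i$, and this produces a hyperedge of $G$ that $C$ misses. Hence
$|C|\ge(1-\delta|Y|)\,\VC(H)\,|V|$. The ratio of the two bounds tends to
$\VC(H)/\LP(H)$ as $\delta\to0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AHK} R.~Aharoni, R.~Holzman and M.~Krivelevich. On a theorem of
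Lov\'asz on covers in $r$-partite hypergraphs. \emph{Combinatorica} 16, 1996.
\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy. Proof
verification and the hardness of approximation problems. \emph{J.~ACM} 45, 1998.
\bibitem{AS} S.~Arora and S.~Safra. Probabilistic checking of proofs: a new
characterization of NP. \emph{J.~ACM} 45, 1998.
\bibitem{Austin} T.~Austin. On the failure of concentration for the
$\ell^\infty$-ball. \emph{Israel J.~Math.} 211, 2016.
\bibitem{BK} N.~Bansal and S.~Khot. Inapproximability of hypergraph vertex cover
and applications to scheduling problems. \emph{ICALP}, 2010.
\bibitem{BG} J.~Brakensiek and V.~Guruswami. The quest for strong
inapproximability results with perfect completeness. \emph{APPROX}, 2017.
\bibitem{DGKR} I.~Dinur, V.~Guruswami, S.~Khot and O.~Regev. A new multilayered
PCP and the hardness of hypergraph vertex cover. \emph{SIAM J.~Comput.} 34, 2005.
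\bibitem{FMW} Y.~Fei, D.~Minzer and S.~Wang. On the hardness of $4$-to-$1$ games
with perfect completeness. arXiv:2610.12378, 2026.
\bibitem{GL} V.~Guruswami and E.~Lee. Strong inapproximability results on
balanced rainbow-colorable hypergraphs. \emph{SODA}, 2015.
\bibitem{GS} V.~Guruswami and R.~Saket. On the inapproximability of vertex cover
on $k$-partite $k$-uniform hypergraphs. \emph{ICALP}, 2010.
\bibitem{KR} S.~Khot and O.~Regev. Vertex cover might be hard to approximate to
within $2-\eps$. \emph{J.~Comput. System Sci.} 74, 2008.
\bibitem{KMTV} A.~Kumar, R.~Manokaran, M.~Tulsiani and N.~Vishnoi. On LP-based
approximability for strict CSPs. \emph{SODA}, 2011.
\bibitem{Lovasz} L.~Lov\'asz. On minimax theorems of combinatorics. Doctoral
thesis, \emph{Matematikai Lapok} 26, 1975.
\bibitem{McDiarmid} C.~McDiarmid. A random recolouring method for graphs and
hypergraphs. \emph{Combin. Probab. Comput.} 2, 1993.
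\bibitem{OAI-UG} OpenAI. The Unique Games Theorem. Preprint,
github.com/openai/math, 2026.
\bibitem{OAI-VC} OpenAI. The factor-two hardness threshold for vertex cover.
Preprint, github.com/openai/math, 2026.
\bibitem{OAI-3col} OpenAI. Hardness of finding large independent sets in
three-colorable graphs. Preprint, 2026 (cited from memory).
\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J.~Comput.} 27,
1998.
\bibitem{SS} S.~Sachdeva and R.~Saket. Nearly optimal NP-hardness of vertex cover
on $k$-uniform $k$-partite hypergraphs. arXiv:1105.4175, 2011.
\bibitem{Weissler} F.~B.~Weissler. Logarithmic Sobolev inequalities and
hypercontractive estimates on the circle. \emph{J.~Funct. Anal.} 37, 1980.
\end{thebibliography}

\appendix
\section{LP Rounding Without the Partition}\label{sec:rounding}

We prove the algorithmic half of Theorem~\ref{thm:main} in a form that allows
partial information. Theorem~\ref{thm:main} is the case $p=k$, in which $U$ is
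the whole vertex set.

\begin{Thm}
Let $3\le p\le k$ with $3p\ge2k+2$. Suppose that a $k$-partite $k$-uniform
hypergraph $G$ is given together with the union $U$ of $p$ of its parts. Then a
cover of size at most $(p-1)\LP(G)$ can be found in polynomial time. For every
$\eps>0$, finding a cover of size at most $(p-1-\eps)\VC(G)$ is NP-hard, even if
the other $k-p$ parts are given as well.
\end{Thm}
\begin{proof}
Consider the linear system $\sum_{v\in e\cap U}z_v=0$, with one equation for each
hyperedge $e$. It has a solution with no zero coordinate: give the value $p-1$ to
one hidden part and $-1$ to the other $p-1$ parts. Compute a basis
$b_1,\dots,b_r$ of the solution space. Each coordinate of $\sum_i\xi^ib_i$ is a
nonzero polynomial in $\xi$ of degree at most $r$. So one of the values
$\xi=1,\dots,r|U|+1$ gives a solution $z$ with no zero coordinate. Every
hyperedge then contains vertices of both signs. For $p=k$ this is a proper
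$2$-coloring.

Let $x$ be an optimal LP solution. Choose $\rho\in[0,1]$ uniformly, and put
$s=\min(\rho,1-\rho)$. Set $T_v=\rho$ if $z_v>0$, set $T_v=1-\rho$ if $z_v<0$,
and set $T_v=2s$ if $v\notin U$. Output $\{v:(p-1)x_v\ge T_v\}$. If this set
missed a hyperedge $e$, we would have
\[
p-1\ \le\ (p-1)\sum_{v\in e}x_v\ <\ \sum_{v\in e}T_v
\ \le\ (p-1)(1-s)+s+2(k-p)s\ \le\ p-1,
\]
where the last step uses $3p\ge2k+2$. So the output is a cover. Each $T_v$ is
uniform on $[0,1]$, and hence its expected size is at most $(p-1)\LP(G)$. The
output changes at only linearly many values of $\rho$, so we can try all
possibilities.

For the hardness, take the $p$-uniform instance from Section~\ref{sec:hyper} and
let $U$ be its vertex set. Add to each hyperedge one private vertex in each of
$k-p$ new parts. This does not change the size of a minimum cover.
\end{proof}

When $p\le k/2$ parts are merged and the others are given, the rounding
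of~\cite{AHK} retains the factor $\frac k2$. We have not determined the threshold
for $\frac k2<p<\frac{2k+2}3$.

\end{document}
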